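\documentclass[12pt,english]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,babel}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Nonexistence of smooth harmonic extensions]{Smooth harmonic extensions fail to exist\\ on a dense set of boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed Riemannian manifold with $\pi_j(N)\ne0$ for some $2\le j\le n-1$. If $j=2$, assume that some point of $N$ lies on no harmonic two-sphere. We prove that the smooth maps $\psi\colon\S^{n-1}\to N$ such that
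\begin{enumerate}
\item[(i)] $\psi$ has no continuous harmonic extension to $\BB^n$, minimizing or not;
\item[(ii)] the same is true for all smooth maps $C^1$-close to $\psi$,
\end{enumerate}
are $W^{1,p}$-dense in every homotopy class, for $1\le p<n-1$. We also show that for $n\ge4$ and any closed target, the Dirichlet problem on balls of dimensions $3,\dots,n$ has a smooth solution for all smooth null-homotopic data if and only if all minimizing maps in dimension $n$ are smooth. Thus the recent positive answer to Schoen's question for maps $\BB^3\to\S^2$ is exceptional. Together with known existence theorems, our results settle that question for all balls and all round spheres.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns classical solutions of the Dirichlet problem for harmonic maps. Let $\BB^n$ be the open unit ball of $\R^n$, $n\ge3$, and let $N\subset\R^d$ be a closed connected Riemannian manifold with second fundamental form $A_N$. The critical points of
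\[
E(u)=\int_{\BB^n}|\nabla u|^2,\qquad u\in W^{1,2}(\BB^n,N),
\]
with a given trace $\vp\in C^\infty(\S^{n-1},N)$ are the weak solutions of
\begin{equation}\label{H}
\left\{
\begin{array}{rcl}
-\Delta u&=&A_N(u)(\nabla u,\nabla u)\qquad\mbox{in }\BB^n,\\
u|_{\partial\BB^n}&=&\vp .
\end{array}\right.
\end{equation}
A weak solution is smooth on each relatively open subset of $\overline{\BB^n}$ on which it is continuous. If it is continuous on all of $\overline{\BB^n}$, we call it a \emph{smooth harmonic extension} of $\vp$. Only null-homotopic maps can have one. We want to know which targets have the property
\begin{itemize}
\item[$(S_n)$] every null-homotopic $\vp\in C^\infty(\S^{n-1},N)$ has a smooth harmonic extension.
\end{itemize}

We first recall what is known. Targets of nonpositive curvature have $(S_n)$ for all $n$, by Hamilton \cite{Ha}. More generally, the regularity theory of Schoen and Uhlenbeck \cite{SU1,SU2} gives $(S_n)$ whenever minimizers have no interior singularities. By a recent theorem of Li \cite{Li}, this applies to the round sphere $\S^k$ when $n\le\min(k,6)$.

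For maps $\BB^3\to\S^2$ direct minimization does not suffice. Hardt and Lin \cite{HL} found data of degree zero with a Lavrentiev gap, for which all minimizers are singular. Mazowiecka and Strzelecki \cite{MS}, building on Almgren and Lieb \cite{AL}, proved that such data are dense in $W^{1,p}$ for $p<2$. These results leave room for a smooth solution which is not a minimizer, and Schoen asked in the 1980s whether one always exists. Ding and Wang \cite{DW} showed that it need not exist in the axially symmetric class. The question itself has just been answered in the affirmative by Tao, Zhou and Zou \cite{TZZ}, who prove that the relaxed energy of Bethuel, Brezis and Coron \cite{BBC} has a smooth minimizer.

One might now expect that singularities of topological type can always be removed at the price of some energy. Our first result shows that, as a rule, they cannot be removed at any price. A \emph{harmonic sphere} is a nonconstant smooth harmonic map $\S^2\to N$.

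\begin{thm}\label{main}
Assume that $\pi_j(N)\neq0$ for some $2\le j\le n-1$. If $j=2$, assume also that some point of $N$ lies on no harmonic sphere. Let $\vp\in C^\infty(\S^{n-1},N)$, $1\le p<n-1$, $\eps>0$ and $M\in\N$. Then there are $\widetilde\vp\in C^\infty(\S^{n-1},N)$ and $\delta>0$ such that
\begin{enumerate}
\item[(i)] $\widetilde\vp$ is homotopic to $\vp$;
\item[(ii)] $\|\vp-\widetilde\vp\|_{W^{1,p}}<\eps$ and $\h^{n-1}(\{\vp\ne\widetilde\vp\})<\eps$;
\item[(iii)] if $\psi\in C^\infty(\S^{n-1},N)$ and $\|\psi-\widetilde\vp\|_{C^1}<\delta$, then every stationary harmonic map with trace $\psi$ which is continuous near $\partial\BB^n$ has at least $M$ singular points. In particular, $\psi$ has no smooth harmonic extension.
\end{enumerate}
\end{thm}

This covers maps $\BB^4\to\S^2$ and $\BB^4\to\S^3$. For $\dim N\ge4$ the extra hypothesis in the case $j=2$ holds for a generic metric, by Moore's bumpy metric theorem \cite{Mo} and its nonorientable version sketched there. We shall not use this fact.

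Much less is needed to obtain a single boundary map without a smooth harmonic extension. Call a map $\S^2\to N$ \emph{essential} if it is not null-homotopic. If $\pi_2(N)\ne0$, the infimum $e_N$ of the energies of essential maps is positive and attained \cite{SaU}. We call the minimizers \emph{least energy spheres}.

\begin{thm}\label{cover}
If $\pi_2(N)\ne0$ and $N$ has $(S_n)$ for some $n\ge3$, then a least energy sphere passes through every point of $N$. Consequently, if $\dim N\ge3$ and $\pi_2(N)\neq 0$, then for an open and dense set of metrics on $N$ the property $(S_n)$ fails for all $n\ge3$.
\end{thm}

For instance, the product $\S^2\times\S^1$ has $(S_3)$ by \cite{TZZ}, but no warped metric $w(t)^2g_{\S^2}+dt^2$ with nonconstant $w$ does. The two theorems lead to a characterization.

\begin{thm}\label{char}
Let $n\ge3$. If $n=3$, assume that $N$ is not covered by least energy spheres. The following are equivalent:
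\begin{enumerate}
\item[(a)] $N$ has $(S_k)$ for $k=3,\dots,n$;
\item[(b)] every energy minimizing map $\BB^n\to N$ is smooth in $\BB^n$.
\end{enumerate}
\end{thm}

The assumption for $n=3$ cannot be dropped, as $\S^2$ satisfies (a) and not (b). For round spheres we get a complete list. Its positive part is due to \cite{TZZ} and \cite{Li}.

\begin{cor}\label{spheres}
Let $n\ge3$ and $k\ge2$. The round sphere $\S^k$ has $(S_n)$ if and only if $(n,k)=(3,2)$ or $n\le\min(k,6)$.
\end{cor}

We do not know which of the targets covered by least energy spheres have $(S_3)$. This includes $\S^2$ with an arbitrary metric.

As in \cite{HL,MS}, we construct $\widetilde\vp$ by inserting small pieces of topology which cancel globally. Since we deal with all solutions, no comparison maps are available. Their role is taken over by the Pohozaev identity, used for nonexistence of harmonic maps by Karcher and Wood \cite{KW}. For $j\ge3$ the inserted pieces have almost no energy, and a pigeonhole argument finds one near which the solution is almost constant.

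The case $j=2$ is the main difficulty. Here a smooth solution could carry the topology along a thin tube of bubbles, and for $N=\S^2$ it does. We exclude this in Section~\ref{necks} by proving that one of the bubbles must pass through the value taken by the map outside the tube. Theorem~\ref{main} is proved in Section~\ref{constr}, and the remaining results in Section~\ref{last}.

We write $B(z,r)$ for open balls, $B_r=B(0,r)$, $m=n-2$, and $\omega_m$ for the volume of $\BB^m$. The boundary energy is $\partial E(\vp)=\int_{\S^{n-1}}|\nabla_T\vp|^2$. For a map $u$ we set
\[
\mu=|\nabla u|^2\,dz,\qquad \theta(z,r)=r^{-m}\mu(B(z,r)),
\]
where $\mu$ vanishes outside the domain of $u$. An index $i$ on these symbols refers to a map $u_i$.

\section{Locating the bubbles}\label{necks}

The following weak form of the no-neck property is our main tool.

\begin{thm}\label{noneck}
Let $u_i\colon\Omega\to N$ be smooth harmonic maps of bounded energy on an open set $\Omega\subset\R^n$, converging in $L^2_{\rm loc}$ to a constant $a$. If $a$ lies on no harmonic sphere, then $u_i\to a$ locally uniformly.
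\end{thm}

In dimension two this follows from Parker's theorem \cite{Pa}. In higher dimensions the closest results we know are the energy identities of Lin and Rivi\`ere \cite{LR} and of Naber and Valtorta \cite{NV}, and the $W^{2,1}$ estimates in \cite{W1,W2}. We need the necks to have small length, so we give a full proof. As in \cite{NV}, radial energy is controlled by stationarity. We implement this with Jones' numbers \cite{Jo}, a blow-up in the spirit of Allard \cite{Al}, and a stopping time of the kind used by David and Semmes \cite{DS}.

For a smooth harmonic map $u$ and a vector field $X$,
\begin{equation}\label{stress}
\int_\Omega |\nabla u|^2\div X-2\,\partial_ku\cdot\partial_lu\,\partial_kX^l
=\int_{\partial\Omega}|\nabla u|^2X\cdot\nu-2\,\partial_\nu u\cdot\partial_Xu .
\end{equation}
A weakly harmonic map is \emph{stationary} if the left side vanishes for all compactly supported $X$. We use four known facts about smooth harmonic maps.
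\begin{itemize}
\item[(F1)] $\theta(z,r)$ is nondecreasing in $r$ as long as $B(z,r)$ lies in the domain.
\item[(F2)] \cite{S} There is $\eps_0>0$ such that $\theta(z,r)\le\eps_0$ implies $r^2|\nabla u|^2\le C\theta(z,r)$ on $B(z,r/2)$.
\item[(F3)] \cite{S,Lin} A sequence of bounded energy has a subsequence converging weakly to a weakly harmonic map $u$, with $\mu_i\rightharpoonup|\nabla u|^2dz+\Theta\,\h^m\llcorner\Sigma$, where $\Sigma$ is $m$-rectifiable.
\item[(F4)] \cite{SaU,Pa} A harmonic map of finite energy on $\R^2$ minus a finite set extends smoothly to $\S^2$. A sequence of harmonic spheres of bounded energy has a subsequence whose images converge in the Hausdorff distance to a finite union of harmonic spheres. The energies converge to the sum of their energies. If the members of the sequence are essential, so is one of the limit spheres.
\end{itemize}
By (F4), the union of the harmonic spheres of energy at most a given constant is closed, and so is the union of the least energy spheres.

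In this section $z=(x,y)\in\R^2\times\R^m$, $\rho=|x|$ and $L=\{x=0\}$.

\begin{defi}
For a ball contained in the domain of $u$ let
\[
\beta(z,r)^2=\min_V\ r^{-n}\int_{B(z,r)}\dist(\cdot,V)^2\,d\mu ,
\]
where $V$ ranges over the affine $m$-planes of $\R^n$.
\end{defi}

Clearly $\beta^2\le\theta$, and
\begin{equation}\label{incl}
\beta(z,r)\le(R/r)^{n/2}\beta(z',R)\qquad\text{if }B(z,r)\subset B(z',R).
\end{equation}
We need two more estimates, in which $u_{z,r}$ is the mean of $u$ over $B(z,r)$:
\begin{gather}
r|\nabla u|\le C\beta(z,r)\ \text{ on }B(z,r/4),\qquad\text{if }\theta(z,r)\le\eps_0,\label{grad}\\
r^{-n}\int_{B(z,r)}|u-u_{z,r}|^2\le C\beta(z,8r)^2 .\label{poinc}
\end{gather}
To check them, let $r=1$ and let $L$ be the optimal plane. In the first case (F2) and Bochner's formula give $\Delta|\nabla u|^2\ge-C|\nabla u|^2$ on $B(z,1/2)$. So \eqref{grad} follows from the mean value inequality with exponent $1/4$ and from
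\begin{equation}\label{holder}
\Big(\int|\nabla u|^{1/2}\Big)^4\le\int\rho^2|\nabla u|^2\ \Big(\int\rho^{-2/3}\Big)^3 .
\end{equation}
If $\dist(z,L)\ge2$, then \eqref{poinc} is Poincar\'e's inequality. Otherwise combine Poincar\'e's inequality on the part of the shell $3<\rho<4$ lying over a unit ball of $L$ with the planar Hardy inequality
\begin{equation}\label{hardy}
\int_{\R^2}|g|^2\le\int_{\R^2}\rho^2|\partial_\rho g|^2 .
\end{equation}
The latter holds for all $g\in C^1(\R^2\setminus\{0\})$ with bounded support.

The key lemma says that a small $\beta$ either decays or, on average, grows rapidly as the scale decreases.

\begin{lem}\label{key}
For each $\Lambda\ge1$ and $\tau\in(0,1)$ there are $s,s'\in(0,1/32)$ and $\eps_1>0$ with the following property. If $u$ is a smooth harmonic map on $B(z,r)$ with $\theta(z,r)\le\Lambda$ and $\beta(z,r)\le\eps_1$, then
\begin{equation}\label{keyineq}
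\beta(z,sr)\le\tau\beta(z,r)+\tau r^{-m}\int_{B(z,r/2)}\beta(z',s'r)\,d\mu(z').
\end{equation}
\end{lem}

\begin{proof}
The numbers $s,s'$ are specified at the end, in terms of constants which do not depend on any particular maps. Suppose that \eqref{keyineq} fails for maps $u_i$ on $B(z_i,1)$ with $0<b_i:=\beta_i(z_i,1)\to0$. After rigid motions the optimal plane is $L$ and $z_i=(x_i,0)$. We pass to subsequences freely.

If $|x_i|>1/8$, then $\theta_i(z_i,1/16)\le Cb_i^2$, and (F2) gives $\beta_i(z_i,s)\le Csb_i$. This is a contradiction for small $s$. So we may assume that $z_i\to z_*=(x_*,0)$ with $|x_*|\le1/8$. We work in the cylinder $Q=\{\rho<1/2,\ |y|<1/2\}$, where $\int\rho^2d\mu_i\le b_i^2$, and write $D_r=L\cap B_r$.

\smallskip\noindent\textsc{Step 1.} We first construct the blow-up. Let $\phi(y)$ and $\zeta(\rho)$ be cutoff functions, with $\zeta$ nonincreasing and equal to $1$ near $0$. Taking $X=\phi\zeta x$ and then $X=\rho^2\zeta\nabla\phi$ in \eqref{stress}, we get for $u=u_i$
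\begin{align}
\int 2\phi\zeta|\nabla_yu|^2&+\phi\rho|\zeta'|\big(2|\partial_\rho u|^2-|\nabla u|^2\big)
=2\int\rho\zeta\,\partial_\rho u\cdot\partial_{\nabla\phi}u\label{idA}\\
&=\int\tfrac12\rho^2\zeta\,\Delta\phi\,|\nabla u|^2-\rho^2\zeta\,\partial_{kl}\phi\,\partial_ku\cdot\partial_lu-\rho^2\zeta'\,\partial_\rho u\cdot\partial_{\nabla\phi}u .\label{idB}
\end{align}
If $\phi$ is a square, \eqref{idA} and Young's inequality give
\begin{equation}\label{cacc}
\int_K|\nabla_yu_i|^2\le C_Kb_i^2\qquad\text{for }K\Subset Q .
\end{equation}
The limit of $\mu_i$ in $Q$ is supported on $L$. Testing with $X=\phi\zeta e$, $e\in L$, shows that it equals $\Theta\,\h^m\llcorner L$ for a constant $\Theta$. By (F2), either $\Theta=0$ or $\Theta\ge\eps_0/\omega_m$.

On compact subsets of the connected set $Q\setminus L$ we have $|\nabla u_i|\le Cb_i$ and $|\Delta u_i|\le Cb_i^2$. Hence, for suitable constants $c_i$, the maps $(u_i-c_i)/b_i$ converge smoothly there to a harmonic function $w$. It satisfies $\int_Q\rho^2|\nabla w|^2\le1$ and $\nabla_yw\in L^2_{\rm loc}(Q)$. By the Cauchy--Schwarz inequality,
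\[
b_i^{-1}x\,\mu_i\rightharpoonup\Theta f\,dy,\qquad
b_i^{-2}\rho^2\mu_i\rightharpoonup\rho^2|\nabla w|^2dz+\Theta|f|^2dy+I ,
\]
where $f\colon D_{1/2}\to\R^2$, and $I$ is a nonnegative measure on $D_{1/2}$. The second limit has mass at most $1$. If $\Theta=0$, we take $f=0$, and \eqref{grad} shows that $I=0$. Expanding the square, we find that for every affine $A\colon\R^m\to\R^2$
\begin{equation}\label{lamA}
b_i^{-2}\dist\big(\cdot,\operatorname{graph}(b_iA)\big)^2\mu_i\rightharpoonup
\lambda_A:=\rho^2|\nabla w|^2dz+\Theta|f-A|^2dy+I .
\end{equation}

The function $f$ is harmonic. Indeed, let $e\in\R^2$. By \eqref{cacc}, the fields $\phi\zeta e$ and $(e\cdot x)\zeta\nabla\phi$ give, respectively,
\[
\int\zeta\,\partial_eu_i\cdot\partial_{\nabla\phi}u_i=O(b_i^2),\qquad
\int(e\cdot x)\zeta\Delta\phi\,d\mu_i=2\int\zeta\,\partial_eu_i\cdot\partial_{\nabla\phi}u_i+O(b_i^2).
\]
Dividing by $b_i$, we get $\Theta\int f\Delta\phi=0$.

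\smallskip\noindent\textsc{Step 2.} Next we describe the singularity of $w$. By \eqref{hardy}, $w\in L^2_{\rm loc}(Q)$. A test function vanishing on $L$ is a $W^{2,2}$ limit of test functions vanishing near $L$, as one sees with a logarithmic cutoff. Therefore
\[
\Delta w=2\pi\,\delta_0(x)\otimes J(y)\quad\text{in }Q
\]
for some distribution $J$ on $D_{1/2}$. Let $\bar w$ be the average of $w$ over rotations of $x$. The right side is invariant under these rotations, so $w-\bar w$ is harmonic in all of $Q$. Integrating the equation against $\phi(y)$ and over a small disc in $x$, we see that $\rho\,\partial_\rho\bar w\to J$ in distributions as $\rho\to0$.

\smallskip\noindent\textsc{Step 3.} We claim that
\begin{equation}\label{flux}
4\pi|J|^2\le\Delta I\quad\text{in }D_{1/2}.
\end{equation}
In \eqref{idA}--\eqref{idB} take $\phi\ge0$ and $\zeta=\zeta_0(\rho/t)$, where $\zeta_0=1$ on $[0,1]$ and $\zeta_0=0$ on $[2,\infty)$. Divide by $b_i^2$, let $i\to\infty$, and then let $t\to0$.

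The first term in \eqref{idB} tends to $\frac12\int\Delta\phi\,(\Theta|f|^2dy+dI)$. The second is $O(t^2)$ by \eqref{cacc}. The third is bounded by a constant times the $L^2$ norm of $\nabla_yw$ on $\{t<\rho<2t,\ y\in\operatorname{supp}\phi\}$, and so it tends to $0$. On the left of \eqref{idA} we drop the first term, which is nonnegative. What remains is
\[
\int\phi\rho|\zeta'|\big(|\partial_\rho w|^2-\rho^{-2}|\partial_\vartheta w|^2-|\nabla_yw|^2\big),
\]
where $\vartheta$ is the polar angle of $x$. The two negative terms tend to $0$, because $w-\bar w$ is smooth and $\nabla_yw\in L^2_{\rm loc}$. The positive one is at least
\[
2\pi\int|\zeta'(\rho)|\int\phi\,|\rho\,\partial_\rho\bar w|^2dy\,d\rho .
\]
By Step 2 and weak lower semicontinuity, $J\in L^2_{\rm loc}$ and $4\pi|J|^2\le\Delta(I+\Theta|f|^2)$.

Repeat this after composing $u_i$ with rigid motions which tend to the identity and carry $L$ to the graph of $b_iA$. This does not change $w$, and by \eqref{lamA} it replaces $f$ by $f-A$. Hence
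\[
4\pi|J|^2\le\Delta I+2\Theta|\nabla f-\nabla A|^2\quad\text{for every affine }A .
\]
Use a fine partition of unity, and let $A$ be a first order Taylor polynomial of $f$ on each piece. This gives \eqref{flux}. In particular $I$ is a subharmonic function, and
\begin{equation}\label{Ibound}
I\le C\ \text{ on }D_{3/8},\qquad\int_{D_{1/8}}|J|^2\le C\mathcal I,\quad\text{where }\mathcal I:=\int_{D_{1/4}}I\le1 .
\end{equation}

\smallskip\noindent\textsc{Step 4.} We bound the left side of \eqref{keyineq}. Let $w_1$ be the Newtonian potential of $2\pi J\,\h^m\llcorner D_{1/8}$. The kernel $(\rho^2+|y|^2)^{-(m+1)/2}$ has integral $C/\rho$ in $y$, so Young's convolution inequality gives $\int_Q\rho^2|\nabla w_1|^2\le C\mathcal I$. The function $w-w_1$ is harmonic in $Q\cap\{|y|<1/8\}$. By \eqref{holder} and the mean value inequality, its gradient is bounded by $C$ on $B(z_*,1/32)$.

If $|x_*|\le2s$, let $A$ be the first order Taylor polynomial of $f$ at $0$. Then $\lambda_A(\overline{B(z_*,s)})\le Cs^{n+2}+C\mathcal I$. If $|x_*|>2s$, use $\beta^2\le\theta$ and the fact that $\rho>s$ on $B(z_*,s)$. In both cases
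\begin{equation}\label{decay}
\limsup_{i\to\infty}\ \beta_i(z_i,s)/b_i\le C_1s+C_1s^{-n/2}\sqrt{\mathcal I}.
\end{equation}

\smallskip\noindent\textsc{Step 5.} Finally we bound the right side from below. Assume $\mathcal I>0$, so that $\Theta\ge\eps_0/\omega_m$. Let $z_i'\to z'\in D_{5/16}$. Suppose that $\beta_i(z_i',s')\le Cb_i$, and let $V_i$ be the optimal planes. The quadratic polynomials $y\mapsto\dist((0,y),V_i)^2$ are nonnegative, and their $\mu_i$-integrals over $B(z_i',s')$ are $O(b_i^2)$. As $\mu_i\rightharpoonup\Theta\,dy$, their coefficients are $O(b_i^2)$. So $V_i$ is the graph of $b_iA_i$ with $A_i$ bounded. By \eqref{lamA} and the bound on $I$ in \eqref{Ibound},
\[
\liminf_{i\to\infty}\frac{\beta_i(z_i',s')}{b_i}\ge\frac1{s'}\Big((s')^{-m}\int_{B(z',s')}I\Big)^{1/2}\ge\frac{c}{(s')^{m+1}}\int_{B(z',s')}I .
\]
This holds trivially if the quotient tends to infinity. Fatou's lemma for weakly convergent measures now gives
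\begin{equation}\label{growth}
\liminf_{i\to\infty}\ b_i^{-1}\int_{B(z_i,1/2)}\beta_i(z',s')\,d\mu_i(z')\ge c_1\mathcal I/s' ,
\end{equation}
which is also true if $\mathcal I=0$.

The constants $C_1,c_1$ do not depend on the sequence. Choose $s$ with $C_1s\le\tau/4$. The right side of \eqref{decay} is then at most $\tau/2+C_2\mathcal I$, where $C_2=C_2(s,\tau)$. Choose $s'$ with $\tau c_1/s'\ge C_2$. By \eqref{decay} and \eqref{growth}, $u_i$ satisfies \eqref{keyineq} for large $i$, a contradiction.
\end{proof}

We now sum over scales to reach the first bubble. The sets $Z_i$ below are needed only in Section~\ref{last}.

\begin{lem}\label{first}
Let $u_i\colon B_5\to N$ be smooth harmonic maps with $u_i\to a$ in $L^2$ and $\mu_i\rightharpoonup\Theta\,\h^m\llcorner L$, where $a\in N$ and $\Theta>0$ are constants. Let $\mu_i(Z_i)\to0$ and $\delta>0$. Then, along a subsequence, there are $z_i\in B_1\setminus Z_i$ and $r_i\to0$ such that the maps $v_i=u_i(z_i+r_i\,\cdot)$ have the following properties.
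\begin{enumerate}
\item[(a)] Away from finitely many planes $\{x=x_l\}$, $1\le l\le k$, they converge locally smoothly to $v=v(x)$, where $v\colon\R^2\cup\{\infty\}\to N$ is harmonic and $|v(\infty)-a|\le\delta$.
\item[(b)] Their energy measures converge to $\big(|\nabla v|^2dx+\sum_l\Theta_l\delta_{x_l}\big)\otimes dy$, where $\Theta_l\ge\eps_0/\omega_m$ and $E(v)+\sum_l\Theta_l\le\Theta$.
\item[(c)] Either $v$ is nonconstant or $k\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
By (F1) there is $\Lambda\ge1$ with $\theta_i(z,r)\le\Lambda$ for $z\in B_2$ and $r\le2$. Apply Lemma~\ref{key} with $\tau=1/(4\Lambda)$. Fix a small $\eps>0$; constants below do not depend on $\eps$ or $i$. For every $r_0>0$ we have $\beta_i\to0$ uniformly on $B_2\times[r_0,2]$. We take $i$ large and omit it in the first two steps.

\smallskip\noindent\textsc{Step 1.} For $z\in B_2$ let $r(z)$ be the largest $r\in(0,1]$ with $\beta(z,r)\ge\eps$, and let $r(z)=0$ if there is none. Define
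\[
\varrho(z)=\inf_{z'\in B_2}\big(r(z')+|z-z'|\big),\qquad
\A_K=\{(z,r):r>0,\ |z|+r\le2,\ \varrho(z)\le Kr\}.
\]
The function $\varrho$ is $1$-Lipschitz. Put $K=2/s'$ and $d\mathfrak m=d\mu(z)\,dr/r$.

We have $\beta\le C\eps$ on $\A_K$. This is clear if $3Kr>1$. Otherwise there is $z'$ with $r(z')+|z-z'|<2Kr$. Then $\beta(z',3Kr)<\eps$, and \eqref{incl} applies.

Let $T=\int_{\A_1}\beta\,d\mathfrak m$. It is finite, since $u$ is smooth and so $\beta(z,r)=O(r)$. Integrate \eqref{keyineq} over $\A_1$. The layer $s(2-|z|)<r\le2-|z|$ has $\mathfrak m$-measure at most $C$, so the left side is at least $T-C\eps$. If $(z,r)\in\A_1$ and $|z'-z|<r/2$, then $(z',s'r)\in\A_K$. Also $\mathfrak m(\A_K\setminus\A_1)\le\mu(B_2)\log K$. Fubini's theorem therefore gives
\[
T-C\eps\le\tau T+\tau\Lambda\int_{\A_K}\beta\,d\mathfrak m\le\tfrac12T+C\eps ,
\]
that is,
\begin{equation}\label{carleson}
T\le C\eps .
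\end{equation}

\smallskip\noindent\textsc{Step 2.} The points with $r(z)=0$ carry little energy. Let $z\in B_1$ be such a point. If $\theta(z,1/8)\le\eps_0$, then $|\nabla u(z)|\le C\eps$ by \eqref{grad}. Otherwise choose $t<1/8$ with $\theta(z,t)=\eps_0$, so that $|\nabla u(z)|^2\le C\eps t^{-2}\beta(z,t)$. For $z'\in B(z,t)$ and $r\in[2t,4t]$ we have $(z',r)\in\A_1$ and $\beta(z,t)\le C\beta(z',r)$. Since $\mu(B(z,t))=\eps_0t^m$, we get
\[
|\nabla u(z)|^2\le C\eps\int_{\A_1}r^{-n}\mathbf 1_{\{|z-z'|<r\}}\,\beta(z',r)\,d\mathfrak m(z',r).
\]
Integrating in $z$, we obtain $\mu(\{z\in B_1:r(z)=0\})\le C\eps^2$.

\smallskip\noindent\textsc{Step 3.} We choose the points. As in \eqref{cacc}, $\kappa_i:=\int_{B_2}|\nabla_yu_i|^2\to0$. By Vitali's covering lemma and $\theta_i\le\Lambda$, the set of $z\in B_1$ at which
\begin{equation}\label{maxK}
\sup_{0<r\le1}r^{-m}\int_{B(z,r)}|\nabla_yu_i|^2\le\sqrt{\kappa_i}
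\end{equation}
fails has $\mu_i$-measure at most $C\sqrt{\kappa_i}$. Moreover $\mu_i(B_1)\to\omega_m\Theta$ and $\varrho(z)\le r(z)$. By Step 2, \eqref{carleson} and Chebyshev's inequality, for small $\eps$ there is $z_i\in B_1\setminus Z_i$ satisfying \eqref{maxK} and
\[
r_i:=r(z_i)>0,\qquad\int_{r_i}^1\beta_i(z_i,r)\,\frac{dr}r\le C\eps .
\]
Necessarily $r_i\to0$. Summing \eqref{poinc} over dyadic radii, we find
\begin{equation}\label{means}
|(u_i)_{z_i,r}-a|\le C\eps+o(1)\qquad\text{for }r_i\le r\le1/16 .
\end{equation}

\smallskip\noindent\textsc{Step 4.} We pass to the limit. By (F1), $R^{-m}\int_{B_R}|\nabla v_i|^2\le\omega_m\Theta+o(1)$ for every $R$. By \eqref{maxK}, $\nabla_yv_i\to0$ in $L^2_{\rm loc}$. So the weak limit $v$ depends only on $x$. By \eqref{stress} with $X$ parallel to $L$, the limit of the energy measures has the form $\bar\mu\otimes dy$, and letting $R\to\infty$ gives $\bar\mu(\R^2)\le\Theta$. By (F2) the convergence is smooth away from the atoms of $\bar\mu$ of mass at least $\eps_0/\omega_m$. Together with (F4) and \eqref{means}, this proves (a) and (b) once $C\eps\le\delta$.

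Finally, $\beta(0,1)\ge\eps$ for each $v_i$. So the limit measure is not carried by a single $m$-plane, which is (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{noneck}]
If $\mu_i\rightharpoonup0$, the claim follows from (F2). Otherwise, by (F3), a subsequence of $\mu_i$ converges to a nonzero $m$-rectifiable measure. Blow up at a point where this measure has a tangent plane, and take a diagonal sequence. We obtain maps as in Lemma~\ref{first}, with the same $a$ and some $\Theta>0$.

Apply that lemma. If $v$ is constant, then $k\ge2$. A fixed rescaling of $v_i$ about $(x_1,0)$ then satisfies the assumptions again, with $v(\infty)$ in place of $a$ and with density $\Theta_1\le\Theta-\eps_0/\omega_m$. After at most $\omega_m\Theta/\eps_0$ steps we reach a harmonic sphere of energy at most $\Theta$ which passes within distance $\delta\omega_m\Theta/\eps_0$ of $a$. As $\delta$ is arbitrary, (F4) shows that $a$ lies on a harmonic sphere.
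\end{proof}

\section{Construction of $\widetilde\vp$}\label{constr}

We first make $\vp$ constant on a small cap. Then we insert there many tiny copies of a null-homotopic map which is essential on a certain flat $j$-disc. We show that a solution with few singular points is almost constant on a hemisphere erected over one of these discs, and smooth in between. This is topologically impossible.

\subsection{Auxiliary propositions}

Let $u$ be stationary in $\BB^n$ and smooth near $\partial\BB^n$, with trace $\psi$. Then \eqref{stress} holds, and $X=z$ gives the Pohozaev identity
\begin{equation}\label{poh}
(n-2)E(u)+\int_{\S^{n-1}}|\partial_\nu u|^2=\partial E(\psi).
\end{equation}
We also need a local version. Write $S(z,r)=\S^{n-1}\cap B(z,r)$.

\begin{lem}\label{bdry}
Let $z\in\S^{n-1}$ and $0<2r\le s\le1$. Let $u$ be harmonic and smooth on $\overline{\BB^n}\cap B(z,s)$, with boundary values $\psi$. Suppose that $|\nabla_T\psi|\le\delta$ on $S(z,s)\setminus S(z,r)$, and put $\eta^2=r^{3-n}\int_{S(z,2r)}|\nabla_T\psi|^2$. Then
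\begin{gather}
r^{3-n}\int_{S(z,r)}|\partial_\nu u|^2\le C\theta(z,2r)+\eta^2,\label{rellich}\\
\theta(z,2r)\le2\theta(z,s)+C(\eta^2+\delta^2).\label{bmono}
\end{gather}
\end{lem}

\begin{proof}
For \eqref{rellich}, use in \eqref{stress} the position vector multiplied by a cutoff function of $B(z,2r)$. Next let $X$ be the radial field centered at $z$. On the unit sphere $X\cdot\nu=|X|^2/2$, so the boundary integrand of \eqref{stress} is at most
\[
b=\tfrac12|X|^2\big(|\nabla_T\psi|^2-|\partial_\nu u|^2\big)+2|X||\partial_\nu u||\nabla_T\psi|
\]
there. Applying \eqref{stress} on $\BB^n\cap B(z,t)$ gives $\partial_t\theta(z,t)\ge-t^{1-n}\int_{S(z,t)}b$. By Young's inequality $b\le3|\nabla_T\psi|^2$. We use this outside $S(z,r)$, and \eqref{rellich} on $S(z,r)$, to get
\[
\int_{S(z,t)}b\le C\delta^2t^{n-1}+Cr^{n-2}\big(\eta^2+\eta\sqrt{\theta(z,2r)}\big).
\]
Integrate over $2r\le t\le s$ and absorb the square root.
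\end{proof}

The next statement is Lemaire's theorem \cite{Le}, combined with the interior and boundary regularity theorems of H\'elein \cite{He} and Qing \cite{Q}. By conformal invariance it applies also to a half-plane and to a hemisphere.

\begin{thm}\label{lemaire}
A weakly harmonic map of finite energy from a two-dimensional disc to $N$ with constant trace is constant.
\end{thm}

\subsection{Construction of $\widetilde\vp$}

If $j=2$, let $a\in N$ lie on no harmonic sphere. If $j\ge3$, let $a$ be any point of $N$.

On a cap of small radius $3r$ we change $\vp$ as follows. First collapse the concentric cap of radius $2r$ to its center. Then, between the radii $2r$ and $r$, follow a fixed path to $a$, and take the value $a$ inside. We obtain a smooth map $\vp_1$, homotopic to $\vp$ and equal to $a$ on a cap $D$. Its gradient is $O(1/r)$, so $\|\vp-\vp_1\|^p_{W^{1,p}}\le Cr^{n-1-p}$. Fix $r$ so that this norm, and the measure of the cap of radius $3r$, are less than $\eps/2$. All further changes take place in $D$.

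We write points of $\R^n$ as $w=(w',w_n)$, with $w'=(\xi',y)\in\R^j\times\R^{n-1-j}$. Set
\[
\xi=(\xi',w_n),\qquad H=\{w_n>0\},\qquad\Gamma=\{\xi=0\}\subset\partial H .
\]
Fix a smooth $f\colon\R^j\to N$, equal to $a$ outside $\BB^j$, which represents a nonzero element of $\pi_j(N,a)$. By transversality there is a smooth $F\colon\R^{n-1}\to\R^j$, with $0$ as a regular value, such that $F(w')=\xi'$ for $|w'|\le2$ and $F(w')=e_1$ for $|w'|\ge3$. For $0<t\le1$ put
\[
g_t=f(F/t).
\]
Then $g_t=a$ for $|w'|\ge3$. The linear homotopy from $F$ to $e_1$ deforms $g_t$ to $a$ without changing it there. Since $\{|F|<t\}$ has measure at most $Ct^j$,
\begin{equation}\label{gt}
\int_{\R^{n-1}}|\nabla g_t|^2\le Ct^{j-2}.
\end{equation}

For $q\in\S^{n-1}$ choose a rotation $R_q$ with $R_qe_n=-q$. For small $\sigma>0$ the chart
\[
\Psi_{q,\sigma}(w)=q+\sigma R_q\big(w',\,w_n+\gamma_\sigma(w')\big),\qquad
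\gamma_\sigma(w')=\sigma^{-1}\big(1-\sqrt{1-\sigma^2|w'|^2}\big),
\]
maps $H\cap B_4$ into $\BB^n$ and $\partial H\cap B_4$ into $\S^{n-1}$. Note that $\gamma_\sigma\to0$ in $C^2_{\rm loc}$ as $\sigma\to0$.

\begin{defi}\label{Phi}
For small $s>0$ choose $K(s)\ge cs^{1-n}$ disjoint balls $B(q,s)$ with $q\in\S^{n-1}$ and $S(q,s)\subset D$. For $\sigma\le s/8$ define $\Phi_{s,t,\sigma}\in C^\infty(\S^{n-1},N)$ by
\begin{enumerate}
\item $\Phi_{s,t,\sigma}(\Psi_{q,\sigma}(w',0))=g_t(w')$ for $|w'|\le3$ and each of the centers $q$;
\item $\Phi_{s,t,\sigma}=\vp_1$ elsewhere.
\end{enumerate}
\end{defi}

This map is homotopic to $\vp_1$. By scaling and \eqref{gt},
\[
\|\Phi_{s,t,\sigma}-\vp_1\|^p_{W^{1,p}}\le C(t)K(s)\sigma^{n-1-p},\qquad
\partial E(\Phi_{s,t,\sigma})\le\partial E(\vp_1)+CK(s)\sigma^{n-3}.
\]
Let $t_i=1/i$. If $j=2$, let $s_i=s$ be fixed, with $K(s)\ge M$. If $j\ge3$, so that $n\ge4$, let $s_i\to0$. In both cases we can choose $\sigma_i\to0$ so that the maps $\Phi_i=\Phi_{s_i,t_i,\sigma_i}$ satisfy
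\begin{equation}\label{Phii}
\|\Phi_i-\vp_1\|_{W^{1,p}}<\eps/2,\qquad\sup_i\partial E(\Phi_i)<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Each $\Phi_i$ has the properties (i) and (ii). Suppose that none of them has (iii). Then there are smooth $\psi_i$ with $\|\psi_i-\Phi_i\|_{C^1}<1/i$, and stationary maps $u_i$ with traces $\psi_i$, smooth near the boundary, which have fewer than $M$ singular points. By \eqref{poh} and \eqref{Phii}, their energies are bounded.

\smallskip\noindent\textsc{Step 1.} We select one of the balls of Definition~\ref{Phi}. At least $K(s_i)-M+1$ of them contain no singular point of $u_i$. Among these let $B(q_i,s_i)$ have the least energy. Then $\theta_i(q_i,s_i)\le C$ if $j=2$, and $\theta_i(q_i,s_i)\le Cs_i\to0$ if $j\ge3$. Apply \eqref{bmono} with $r=4\sigma_i$. By \eqref{gt}, $\eta^2\le Ct_i^{j-2}+o(1)$. So the maps
\[
U_i=u_i\circ\Psi_{q_i,\sigma_i}\colon\ \overline H\cap B_2\to N
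\]
are smooth and have bounded energy. If $j\ge3$, their energies tend to $0$. On $\partial H\cap B_2$ we have
\begin{equation}\label{data}
\|U_i-f(\xi'/t_i)\|_{C^1}\to0 .
\end{equation}

The maps $U_i$, and their blow-ups, become harmonic after changes of variables which tend to the identity in $C^1$. We can therefore apply (F2), (F3) and Theorem~\ref{noneck} to them.

\smallskip\noindent\textsc{Step 2.} Let $j\ge3$. We claim that $U_i\to a$ uniformly on the hemisphere
\[
\Sigma=\{|\xi|=1,\ w_n\ge0,\ y=0\}.
\]
Take any $p_i\in\Sigma$. Let $p_i'$ be its projection to $\partial H$, and let $d_i=|p_i-p_i'|$. By \eqref{data} we may assume $d_i>0$. If $d_i\ge c>0$, the convergence $U_i(p_i)\to a$ follows from (F2), because $U_i\to a$ in $W^{1,2}$.

Suppose that $d_i\to0$. On the part of the sphere corresponding to $B(p_i',1/4)$ we have $|\nabla_T\psi_i|\le1/i$. Hence \eqref{bmono} shows that $U_i(p_i'+d_i\,\cdot)$ has energy $o(1)$ on $H\cap B_2$. Its trace tends to $a$, so (F2) again gives $U_i(p_i)\to a$.

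Now $U_i$ is continuous on the half-ball $\{|\xi|\le1,\ w_n\ge0,\ y=0\}$. So its restriction to the boundary of this half-ball is null-homotopic. By the claim and \eqref{data}, this restriction is uniformly close to the map which equals $f(\xi'/t_i)$ on the flat face and $a$ on $\Sigma$. That map is not null-homotopic, a contradiction.

\smallskip\noindent\textsc{Step 3.} From now on $j=2$. Along a subsequence, the matrix-valued measures $(\partial_kU_i\cdot\partial_lU_i)\,dw$ converge on $\overline H\cap B_2$ to a positive semidefinite $P$. In this step and the next, $\mu$ denotes its trace. We claim that
\begin{equation}\label{tangent}
\int\div X\,d\mu-2\,\nabla X:dP=0
\end{equation}
for all $X\in C_c^\infty(B_2,\R^n)$ tangent both to $\partial H$ and to $\Gamma$.

To see this, push $X$ forward by the chart and apply \eqref{stress} to $u_i$. The new field is tangent to the sphere. By \eqref{rellich}, the rescaled boundary term is therefore at most $C\|\partial_XU_i\|_{L^2(\partial H)}$. The $\xi'$-components of $X$ are $O(|\xi'|)$ on $\partial H$. Thus $\partial_X[f(\xi'/t_i)]$ is bounded, and it is supported in $\{|\xi'|\le t_i\}$. By \eqref{data} the boundary term tends to $0$, which proves \eqref{tangent}.

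\smallskip\noindent\textsc{Step 4.} We blow up at a suitable point of $\Gamma$. Radial fields centered at $z\in\Gamma$ are admissible in \eqref{tangent}. Hence $\bar\theta(z,r)=r^{-m}\mu(\overline{B(z,r)})$ is nondecreasing in $r$. Its limit $\Theta(z)$ as $r\to0$ satisfies the usual monotonicity formula
\begin{equation}\label{mono}
\bar\theta(z,r)-\Theta(z)=2\int_{0<|w-z|\le r}\frac{(w-z)\otimes(w-z)}{|w-z|^{n}}:dP .
\end{equation}
The function $\Theta$ is finite and upper semicontinuous on $\Gamma\cap B_1$. By Baire's theorem it has a point of continuity $z_0$. For $z\in\Gamma$, $R>0$, a fixed small $r>0$ and all small $\lambda$,
\[
\Theta(z_0+\lambda z)\le\bar\theta(z_0+\lambda z,\lambda R)\le\bar\theta(z_0+\lambda z,r).
\]
Letting $\lambda\to0$ and then $r\to0$, we see that $\bar\theta(z_0+\lambda z,\lambda R)-\Theta(z_0+\lambda z)\to0$.

Apply \eqref{mono} at the centers $z_0+\lambda z$, for $z=0$ and for $z$ in a basis of $\Gamma$, and pass to a diagonal subsequence. We obtain $\lambda_i\to0$, with $t_i/\lambda_i\to0$, such that the maps $V_i=U_i(z_0+\lambda_i\,\cdot)$ have bounded energy on $H\cap B_5$ and
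\begin{equation}\label{sym}
\int_{H\cap B_5}|\xi\cdot\nabla_\xi V_i|^2+|\nabla_yV_i|^2\to0 .
\end{equation}
Their weak limit depends only on $\xi/|\xi|$. It defines a weakly harmonic map of finite energy on the hemisphere $\S^2_+$ with trace $a$. By Theorem~\ref{lemaire}, $V_i\to a$ in $L^2(H\cap B_5)$.

\smallskip\noindent\textsc{Step 5.} We choose the hemisphere. For $1/2<R<3$ and $|y|<2$ let
\[
h_i(R,y)=\int_{\S^2_+}\big(|\xi\cdot\nabla_\xi V_i|^2+|\nabla_yV_i|^2\big)(R\omega,y)\,d\omega .
\]
This is a function of $m$ variables, and it tends to $0$ in $L^1$ by \eqref{sym}. By the weak type inequality there are $R_i\in[1,2]$ and $|y_i|\le1$ such that the maximal function of $h_i$ at $(R_i,y_i)$ tends to $0$. We claim that $V_i\to a$ uniformly on
\[
\Sigma_i=\{|\xi|=R_i,\ w_n\ge0,\ y=y_i\}.
\]

Take $p_i\in\Sigma_i$, and define $p_i'$ and $d_i>0$ as in Step 2. If $d_i\ge c>0$, then $V_i(p_i)\to a$ by Step 4 and Theorem~\ref{noneck}. If $d_i\to0$, consider $W_i=V_i(p_i'+d_i\,\cdot)$. The points $p_i'$ stay away from $\Gamma$, so \eqref{bmono} applies as in Step 2. It gives
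\[
\limsup_{i\to\infty}\int_{H\cap B_R}|\nabla W_i|^2\le CR^m\qquad\text{for all }R .
\]
By the choice of $(R_i,y_i)$, a weak limit $W$ is independent of $y$ and of the limiting direction of $\xi(p_i)$. These are $m$ independent directions parallel to $\partial H$. So $W$ is a weakly harmonic map of a half-plane, with finite energy and trace $a$. By Theorem~\ref{lemaire}, $W\equiv a$. Theorem~\ref{noneck} now yields $V_i(p_i)=W_i(e_n)\to a$.

The claim gives the same topological contradiction as in Step 2, on the half-ball bounded by $\Sigma_i$ and $\partial H$. Hence some $\Phi_i$ has (iii), and we take it as $\widetilde\vp$.
\end{proof}

\begin{rem}
Theorem~\ref{main} is false for $p>n-1$. A map which is $W^{1,p}$-close to a constant then takes values in a small geodesic ball. It has a smooth harmonic extension by the theorem of Hildebrandt, Kaul and Widman \cite{HKW}.
\end{rem}

\section{Targets for which smooth extensions always exist}\label{last}

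We now use boundary maps for which the bound on $E(u)$ given by \eqref{poh} is sharp, or nearly so. We return to the coordinates $z=(x,y)\in\R^2\times\R^m$.

\begin{proof}[Proof of Theorem \ref{cover}]
\textsc{Step 1.} Fix $a\in N$. Choose smooth essential maps $f_i\colon\R^2\cup\{\infty\}\to N$ with $E(f_i)\to e_N$ and $f_i=a$ for $|x|\ge1/i$. They are obtained by attaching a long logarithmic neck to a least energy sphere and rescaling. The map $\vp_i(x,y)=f_i(x)$ on $\S^{n-1}$ is null-homotopic, so it has a smooth harmonic extension $u_i$. Moreover,
\[
\partial E(\vp_i)\le(1+o(1))\,\h^{m-1}(\S^{m-1})\,E(f_i)=m\omega_me_N+o(1).
\]

If $|y|^2<1-i^{-2}$, the slice $u_i(\cdot,y)$, extended by $a$, is essential. Indeed, its domain can be moved within $\overline{\BB^n}$, keeping its boundary fixed, to a spherical cap on which $u_i=f_i(x)$. So each such slice has energy at least $e_N$. Let
\[
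h_i(y)=\Big|\int|\nabla u_i(x,y)|^2dx-e_N\Big| .
\]
Comparing the lower bound with \eqref{poh}, we find
\[
\int_{\BB^n}|\nabla_yu_i|^2\to0,\qquad\int_{\S^{n-1}}|\partial_\nu u_i|^2\to0,\qquad\int_{\BB^m}h_i\to0 .
\]
Now \eqref{stress} with $X=|x|^2y$ gives
\[
m\int|x|^2d\mu_i\le3\int_{\S^{n-1}}|x|^2\big(|\nabla_T\vp_i|^2+|\partial_\nu u_i|^2\big)+o(1)\to0 .
\]
Thus $\mu_i\rightharpoonup e_N\h^m\llcorner L$. The weak limit of $u_i$ is constant, and its trace is $a$.

\smallskip\noindent\textsc{Step 2.} Let $Z_i$ be the set of points $(x,y)$ such that the maximal function of $h_i$ at $y$ exceeds $\|h_i\|_{L^1}^{1/2}$. Then $\mu_i(Z_i)\to0$. Apply Lemma~\ref{first}, after dilating by the factor $5$. The full slices $v_i(\cdot,y)$, $|y|<1$, are essential. By the choice of $Z_i$, their mean energy tends to $e_N$.

Let $c>0$ be the least of the numbers $\Theta_l$ and, if $v$ is nonconstant, $E(v)$. Cut each slice along the circles $|x|=R$ and $|x-x_l|=1/R$. Close both sides of each cut with a small disc in $N$. Fix $R$ so large that, for large $i$, these discs have total energy less than $c/10$, and so does $v$ outside the region between the circles. We get $k+2$ maps of $\S^2$: an outer piece, a middle piece homotopic to $v$, and $k$ inner pieces. Their homotopy classes do not depend on $y$.

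At least one piece is essential, and it has energy at least $e_N$ for every $y$. So every other piece has mean energy less than $c/5$. But each inner piece has mean energy at least $4c/5$, and so does the middle piece if $v$ is nonconstant. This excludes $k\ge2$. Hence $v$ is nonconstant, and the middle piece is the essential one. As $E(v)\le e_N$, the map $v$ is a least energy sphere, and it passes within $\delta$ of $a$. By (F4), $a$ itself lies on a least energy sphere.

\smallskip\noindent\textsc{Step 3.} Let $\dim N\ge3$. Take any metric $h$ on $N$, and a least energy sphere $v$ for $h$. Choose a ball $U$ with center $a$ whose closure misses the image of $v$. Let $h'=(1+\chi)h$, where $\chi\ge0$ is small in $C^\infty$, vanishes on the image of $v$, and equals a constant $\kappa>0$ on $U$.

Let $h''$ be $C^2$-close to $h'$. By the monotonicity formula for minimal surfaces, an $h''$-harmonic sphere through $a$ has $h$-energy at least $c>0$ over $U$. If it is essential, its $h'$-energy is therefore at least $e_N+c\kappa$, where $e_N$ refers to $h$. The $h'$-energy of $v$ is $e_N$. So, for $h''$ close enough to $h'$, no least energy sphere of $h''$ passes through $a$.
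\end{proof}

The next observation is the equality case of \eqref{poh}. It is of the same kind as the uniqueness theorems of \cite{KW} and of Knops and Stuart \cite{KS}.

\begin{lem}\label{cone}
Let $\vp\colon\S^{n-1}\to N$ be a nonconstant smooth harmonic map and $u_0(z)=\vp(z/|z|)$. If $E(u_0)\le E(u)$ for all smooth extensions $u$ of $\vp$, then $\vp$ has no smooth harmonic extension.
\end{lem}

\begin{proof}
Let $u$ be one. Since $\partial E(\vp)=(n-2)E(u_0)$, \eqref{poh} gives $\partial_\nu u=0$. So $u$ and $u_0$ have the same Cauchy data. Their difference $w$, extended by zero, satisfies $|\Delta w|\le C(|w|+|\nabla w|)$ locally in $\R^n\setminus\{0\}$. By unique continuation \cite{Ar}, $u=u_0$. But $u_0$ is discontinuous.
\end{proof}

\begin{lem}\label{four}
If $N$ has $(S_4)$, then $\pi_2(N)=\pi_3(N)=0$.
\end{lem}

\begin{proof}
Theorem~\ref{main}, applied to a constant $\vp$, gives $\pi_3(N)=0$. Suppose that $\pi_2(N)\ne0$. Let $v$ be a least energy sphere, let $\Pi\colon\mathbb C^2\setminus\{0\}\to\mathbb{CP}^1=\S^2$ be the projection, and put $u_0=v\circ\Pi$. Then $\vp=u_0|_{\S^3}$ is harmonic and null-homotopic. We verify the hypothesis of Lemma~\ref{cone} by the averaging method of Coron and Gulliver \cite{CG}.

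Let $u$ be a smooth extension of $\vp$. Let $D$ be the intersection of $\BB^4$ with an affine complex line which misses $0$. Then $\Pi$ maps $D$ conformally onto a disc in $\S^2$. The homotopy $u\big((1-s)z+sz/|z|\big)$ joins $u|_D$ to $u_0|_D$ and is constant on $\partial D$. So replacing $v$ on $\Pi(D)$ by $u\circ(\Pi|_D)^{-1}$ gives an essential map. It follows that $E(u|_D)\ge E(u_0|_D)$. Integrating over parallel lines and averaging over their directions, we get $\frac12E(u)\ge\frac12E(u_0)$. Lemma~\ref{cone} now contradicts $(S_4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
By the dimension reduction of \cite{SU1}, (b) holds if and only if for $3\le k\le n$ there is no minimizer on $\BB^k$ of the form $\vp(z/|z|)$ with $\vp$ smooth and nonconstant. In that case minimizers on $\BB^k$ with smooth data are smooth up to the boundary \cite{SU1,SU2}. This gives (a).

Assume (a). By Theorem~\ref{main}, $\pi_j(N)=0$ for $3\le j\le n-1$. Also $\pi_2(N)=0$, by Lemma~\ref{four} if $n\ge4$ and by Theorem~\ref{cover} if $n=3$. If a minimizer $\vp(z/|z|)$ as above existed, $\vp$ would therefore be null-homotopic. Lemma~\ref{cone} would then contradict $(S_k)$.
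\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
The case $(3,2)$ is \cite[Theorem 1.7]{TZZ}. By \cite{Li}, the singular set of a stable stationary map into $\S^k$, $k\ge3$, has codimension at least $\min(k,6)+1$. So minimizers are smooth if $n\le\min(k,6)$, and $(S_n)$ holds.

Three cases remain. If $3\le k\le n-1$, apply Theorem~\ref{main} with $j=k$. If $k=2$ and $n\ge4$, apply it with $j=3$. If $k\ge n\ge7$, let $u_0(z)=(z/|z|,0)\in\S^k$. Its trace is null-homotopic. It is a minimizer, as J\"ager and Kaul \cite{JK} showed: for $u=u_0+w$ with the same trace, Hardy's inequality gives
\[
E(u)-E(u_0)=\int_{\BB^n}|\nabla w|^2-\frac{n-1}{|z|^2}|w|^2\ge0 .
\]
By Lemma~\ref{cone}, $(S_n)$ fails.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Al} W. K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972).
\bibitem{AL} F. J. Almgren, E. H. Lieb, Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds, \emph{Ann. of Math.} 128 (1988).
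\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem{BBC} F. Bethuel, H. Brezis, J.-M. Coron, Relaxed energies for harmonic maps, in \emph{Variational Methods}, Birkh\"auser, 1990.
\bibitem{CG} J.-M. Coron, R. Gulliver, Minimizing $p$-harmonic maps into spheres, \emph{J. Reine Angew. Math.} 401 (1989).
\bibitem{DS} G. David, S. Semmes, Singular integrals and rectifiable sets in $\R^n$, \emph{Ast\'erisque} 193 (1991).
\bibitem{DW} W. Ding, G. Wang, Nonexistence of smooth axially symmetric harmonic maps from $B^3$ into $S^2$, \emph{J. Partial Differ. Equ.} 24 (2011).
\bibitem{Ha} R. S. Hamilton, \emph{Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.
\bibitem{HL} R. Hardt, F.-H. Lin, A remark on $H^1$ mappings, \emph{Manuscripta Math.} 56 (1986).
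\bibitem{He} F. H\'elein, R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne, \emph{C. R. Acad. Sci. Paris} 312 (1991).
\bibitem{HKW} S. Hildebrandt, H. Kaul, K.-O. Widman, An existence theorem for harmonic mappings of Riemannian manifolds, \emph{Acta Math.} 138 (1977).
\bibitem{JK} W. J\"ager, H. Kaul, Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems, \emph{J. Reine Angew. Math.} 343 (1983).
\bibitem{Jo} P. W. Jones, Rectifiable sets and the traveling salesman problem, \emph{Invent. Math.} 102 (1990).
\bibitem{KW} H. Karcher, J. C. Wood, Non-existence results and growth properties for harmonic maps and forms, \emph{J. Reine Angew. Math.} 353 (1984).
\bibitem{KS} R. J. Knops, C. A. Stuart, Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity, \emph{Arch. Rational Mech. Anal.} 86 (1984).
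\bibitem{Le} L. Lemaire, Applications harmoniques de surfaces riemanniennes, \emph{J. Differential Geom.} 13 (1978).
\bibitem{Li} X. Li, Optimal regularity of stable harmonic maps to spheres, arXiv:2608.20272.
\bibitem{Lin} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Ann. of Math.} 149 (1999).
\bibitem{LR} F.-H. Lin, T. Rivi\`ere, Energy quantization for harmonic maps, \emph{Duke Math. J.} 111 (2002).
\bibitem{MS} K. Mazowiecka, P. Strzelecki, The Lavrentiev gap phenomenon for harmonic maps into spheres holds on a dense set of zero degree boundary data, arXiv:1406.0601.
\bibitem{Mo} J. D. Moore, Bumpy Riemannian metrics and closed parametrized minimal surfaces in Riemannian manifolds, arXiv:1012.3906; revision of \emph{Trans. Amer. Math. Soc.} 358 (2006).
\bibitem{NV} A. Naber, D. Valtorta, Energy identity for stationary harmonic maps, arXiv:2401.02242.
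\bibitem{Pa} T. H. Parker, Bubble tree convergence for harmonic maps, \emph{J. Differential Geom.} 44 (1996).
\bibitem{Q} J. Qing, Boundary regularity of weakly harmonic maps from surfaces, \emph{J. Funct. Anal.} 114 (1993).
\bibitem{SaU} J. Sacks, K. Uhlenbeck, The existence of minimal immersions of $2$-spheres, \emph{Ann. of Math.} 113 (1981).
\bibitem{S} R. Schoen, Analytic aspects of the harmonic map problem, in \emph{Seminar on Nonlinear Partial Differential Equations}, MSRI Publ. 2, Springer, 1984.
\bibitem{SU1} R. Schoen, K. Uhlenbeck, A regularity theory for harmonic maps, \emph{J. Differential Geom.} 17 (1982).
\bibitem{SU2} R. Schoen, K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, \emph{J. Differential Geom.} 18 (1983).
\bibitem{TZZ} H. Tao, J. Zhou, W. Zou, Continuous harmonic extensions and the relaxed Dirichlet energy in the three-ball, arXiv:2612.30079.
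\bibitem{W1} \emph{Hessian estimates for stationary harmonic maps}, preprint, arXiv:2612.13666.
\bibitem{W2} \emph{$W^{2,1}$ estimate for stationary harmonic maps}, preprint, arXiv:2612.14977.
\end{thebibliography}

\end{document}
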